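\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sel}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[Convexity and the prime number theorem in the Selberg class]
{Sharpness of the convexity bound and failure of the prime number theorem in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

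\begin{document}

\begin{abstract}
We prove that the exponent in the convexity bound is optimal in the Selberg
class. In every degree $d\ge7$ and for every $\eta>0$, there are entire
functions with a standard functional equation and bounded, completely
multiplicative coefficients whose values on the critical line reach
$\qq^{1/4}/(\log\qq)^{1+\eta}$, where $\qq$ is the analytic conductor. Thus
the Lindel\"of hypothesis fails in this class, and the power of the logarithm
in Soundararajan's weak subconvexity theorem cannot be raised above $1$. We
also show that a member of the class can vanish on the line $\Re(s)=1$, so
that the prime number theorem fails, and that a member can have a pole at
$s=1$ without being divisible by the Riemann zeta function.

The proofs use a Fourier interpolation formula whose nodes are the primes. It
lets us impose a functional equation on a Dirichlet series by changing only
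the coefficients at primes, and that leaves room for an Euler product.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Which theorems about $L$-functions follow from the functional equation and
the Euler product alone? The convexity bound is one of them. Others, such as
subconvexity and nonvanishing at the edge of the critical strip, are proved
using twists, periods, or Rankin--Selberg convolutions, but they have been
expected to hold for every Dirichlet series that satisfies Selberg's axioms.
In this paper we show that they do not. Our results are unconditional, and
they come from an interpolation formula in the spirit of the one that Cohn,
Kumar, Miller, Radchenko, and Viazovska \cite{CKMRV} used to minimize energy.

\subsection{The Selberg class}

Write $s=\sigma+it$ and $f^*(s)=\overline{f(1-\overline{s})}$. The
\emph{Selberg class} $\Sel$, introduced in \cite{Sel}, consists of the series
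$F(s)=\sum_{n\ge1}a_nn^{-s}$ with the following properties:
\begin{enumerate}
\item $a_n\ll_\delta n^\delta$ for every $\delta>0$;
\item $(s-1)^mF(s)$ is entire of finite order for some integer $m\ge0$;
\item for some $Q>0$, $\lambda_j>0$, $\Re(\mu_j)\ge0$, and $|\omega|=1$, the
function $\Phi(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)F(s)$ satisfies
$\Phi=\omega\Phi^*$; and
\item $\log F(s)=\sum_n b_nn^{-s}$ for $\sigma>1$, where $b_n$ is supported
on prime powers and $b_n\ll n^{\vartheta}$ for some $\vartheta<1/2$.
\end{enumerate}
See \cite{CG93,Pe} for background. We will need only functional equations of
the shape that occurs for automorphic forms. Let
$\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$.

\begin{definition}
An \emph{admissible gamma factor of degree $d$} is a product
$\gamma(s)=\prod_{j=1}^d\Gamma_\R(s+\mu_j)$ with $\Re(\mu_j)>0$ for all $j$.
\end{definition}

Given $\gamma$, a conductor $q\ge1$, and a root number $\omega$ with
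$|\omega|=1$, we consider the functional equation
\begin{equation}\label{eq:FE}
\Lambda=\omega\Lambda^*,\qquad\text{where }\Lambda(s)=q^{s/2}\gamma(s)F(s).
\end{equation}
Its \emph{analytic conductor} is $\qq(t)=q(2+|t|)^d$. In all of our theorems
$q$ may be taken to be an integer.

\subsection{The convexity bound}

The Phragm\'en--Lindel\"of principle gives
$F(1/2+it)\ll_\delta\qq(t)^{1/4+\delta}$ for $F\in\Sel$ satisfying
\eqref{eq:FE}. The Lindel\"of hypothesis for $\Sel$ asserts that $1/4$ can be
replaced with $0$ (see \cite{CG06}), and the subconvexity problem asks for
any exponent less than $1/4$. For standard automorphic $L$-functions, Nelson
\cite{Ne} has solved this problem in the $t$-aspect in every degree.

Much less has been deduced from axioms. Heath-Brown \cite{HB} removed the
$\delta$ from the convexity bound under suitable hypotheses. The strongest
result we know of is Soundararajan's weak subconvexity theorem \cite{So}. It
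applies, in particular, to entire functions satisfying \eqref{eq:FE} that have
an Euler product $\prod_p\prod_{j\le d}(1-\alpha_j(p)p^{-s})^{-1}$ with
$|\alpha_j(p)|\le1$, and it says that
\begin{equation}\label{eq:sound}
F(1/2+it)\ll_{\gamma,\delta}\frac{\qq(t)^{1/4}}{(\log\qq(t))^{1-\delta}}
\end{equation}
for every $\delta>0$. Our first theorem shows that \eqref{eq:sound} is
essentially the truth.

\begin{theorem}\label{thm:convexity}
Let $\gamma$ be an admissible gamma factor of degree $d\ge7$, and let
$0<\eta\le1$. There are constants $c,q_0>0$ with the following property. For
every $q\ge q_0$ and every $\omega$, there is an entire function $F\in\Sel$
satisfying \eqref{eq:FE}, with completely multiplicative coefficients
$|a_n|\le1$, such that
\[
|F(1/2+it)|\ge c\,\frac{\qq(t)^{1/4}}{(\log\qq(t))^{1+\eta}}
\]
for $t=0$ and for $t=2,4,8,16,\dots$.
\end{theorem}

These functions satisfy the hypotheses of \eqref{eq:sound}, with
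$\alpha_1(p)=a_p$ and $\alpha_j(p)=0$ for $j>1$. Fixing $q$ gives a statement
in the $t$-aspect, while fixing $t=0$ gives one in the conductor aspect. Let
$\mu_F(\sigma)$ denote the infimum of the exponents $A$ for which
$F(\sigma+it)\ll|t|^A$ as $|t|\to\infty$.

\begin{corollary}
For each $d\ge7$, some $F\in\Sel$ of degree $d$ satisfies
$\mu_F(\sigma)=d(1-\sigma)/2$ for $0\le\sigma\le1$. Furthermore, the exponent
$1-\delta$ in \eqref{eq:sound} cannot be replaced with any number greater
than $1$, in either aspect.
\end{corollary}

The first assertion holds because $\mu_F$ is convex, with $\mu_F(0)=d/2$,
$\mu_F(1)=0$, and $\mu_F(1/2)\ge d/4$. Thus, any proof of subconvexity in
degree at least $7$ must use something beyond Selberg's axioms.

\subsection{The edge of the critical strip}

The prime number theorem for $F\in\Sel$ is the assertion that
$\sum_{n\le x}b_n\log n=m_Fx+o(x)$, where $m_F$ is the order of the pole at
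$s=1$. Proving it is listed in \cite{AIM} as one of the main problems about
$\Sel$. Kaczorowski and Perelli \cite{KP03} showed that it is equivalent to
the nonvanishing of $F$ on the line $\sigma=1$, and they deduced it from a
weak form of Selberg's orthonormality conjecture. For automorphic
$L$-functions, nonvanishing is a theorem of Jacquet and Shalika \cite{JS}.

\begin{theorem}\label{thm:pnt}
Let $\gamma$ be an admissible gamma factor of degree $d\ge12$. For every
sufficiently large $q$ and every $\omega$, there is an entire function
$F\in\Sel$ that satisfies \eqref{eq:FE} and has a simple zero at $s=1$. Its
coefficients at primes are $a_p=-1+O(1/\log p)$.
\end{theorem}

The location of the zero is not special. For each real $u$, the function
$F(s-iu)$ is in $\Sel$ and vanishes at $1+iu$, and for this function
$\sum_{n\le x}b_n\log n\sim-x^{1+iu}/(1+iu)$.

A related expectation, modeled on Dedekind's conjecture for number fields, is
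that every $F\in\Sel$ with a pole at $s=1$ is the product of $\zeta$ with
another member of $\Sel$. Conrey and Ghosh \cite{CG93} proved it assuming
Selberg's conjectures. It fails even for series with positive coefficients.

\begin{theorem}\label{thm:pole}
For each $d\ge8$, there is a function $F\in\Sel$ of degree $d$ that has
positive coefficients and a simple pole at $s=1$, and that vanishes at none of
the nontrivial zeros of $\zeta$.
\end{theorem}

As far as we know, the questions answered by these three theorems were open.
We emphasize that the theorems are about the axioms, and say nothing against
the corresponding conjectures for automorphic $L$-functions. Our examples also
lie outside the narrower class of \cite{FPRS}, which requires Euler factors of
full degree.

\subsection{Interpolation}

Equation \eqref{eq:FE} can be written as $F=\chi F^*$, where
\[
\chi(s)=\omega q^{1/2-s}\gamma^*(s)/\gamma(s).
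\]
There is an associated integral transform. For $f\in C_c^\infty(0,\infty)$,
set
\[
\varphi(s)=\int_0^\infty f(x)x^{s-1}\,dx\quad\text{and}\quad
\widehat{f}(y)=\frac1{2\pi i}\int_{(0)}\varphi(s)\chi(s)y^{s-1}\,ds,
\]
where $(\sigma)$ denotes the vertical line with real part $\sigma$. For the
functional equation of $\zeta$, this is the Fourier transform of the even
extension of $f$. In general $\widehat f$ decreases rapidly, as one sees by
moving the contour to the left.

\begin{theorem}\label{thm:interpolation}
Let $\gamma$ be an admissible gamma factor of degree $d\ge7$, and let $q$ be
sufficiently large. For each $x>0$ there are bounded sequences $a_p(x)$ and
$\widetilde a_p(x)$, indexed by the primes, such that
\[
f(x)=\sum_pa_p(x)f(p)+\sum_p\widetilde a_p(x)\widehat f(p)
\]
for all $f\in C_c^\infty(0,\infty)$.
\end{theorem}

Formulas that recover a function from samples of it and of its Fourier
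transform originate with Radchenko and Viazovska \cite{RV}, and with
\cite{CKMRV} in the case of double nodes. Our construction has a parallel in
\cite[Section~3.1]{CKMRV}. There, an interpolation formula is obtained by
solving an inhomogeneous functional equation with generating functions
supported on the nodes. The solution completes a point mass to a measure that
is discrete on both sides of the Fourier transform. We do the same with
$x^{-s}$ in place of a Gaussian and with Dirichlet series as generating
functions. The completed measure is then a Dirichlet series with a functional
equation, and the completion has changed only its coefficients at primes.

Several other precedents should be mentioned. Bondarenko, Radchenko, and Seip
\cite{BRS} built Dirichlet series with functional equations from the modular
interpolation bases, and Hecke had already found infinite-dimensional spaces
of solutions in degree $2$ (see \cite[Section~2.2]{Pe}). Neither construction
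provides Euler products. Ramos and Sousa \cite{RS} and Kulikov, Nazarov, and
Sodin \cite{KNS} showed that, for nodes denser than the critical density,
analytic estimates can take the place of modular forms. That is the situation
here. Seip \cite{Se} and Bochkov and Romanov \cite{BR} used primes in short
intervals to turn Mellin integrals into sums over primes, and so constructed
Euler products with prescribed zeros but with no functional equation. Finally,
planting oscillations at sparse heights in a continuous model, and then
discretizing it, is a technique from the theory of Beurling primes \cite{DMV}.

\subsection{Proof techniques}

The functional equation is easy to solve approximately. Suppose we move the
mass of a measure $\xi$ onto nearby primes, preserving a few moments in each
short interval. The Mellin transform $E$ of the error continues across the
critical strip with polynomial growth, and $E+\chi E^*$ satisfies the
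functional equation. When $d$ and $q$ are large, $\chi E^*$ is the Mellin
transform of a small density. We can move that density onto the primes as
well, and iterate. The result is a bounded operator that solves the linear
problem. The Euler product is then a fixed point, because the coefficients at
composite numbers depend at least quadratically on those at primes.

To reach the convexity bound, we must run this argument on the line
$\sigma=1$ itself, with coefficients that are almost as large as the axioms
permit. No power of $x$ can be lost there, and we use a norm that only just
makes the Dirichlet series converge. The nonlinear estimate then comes from
Shiu's theorem. Theorem~\ref{thm:pnt} requires a further idea, since an Euler
product with a zero at $s=1$ is not a small perturbation of $1$. Instead we
perturb $1/\zeta$. Its poles obstruct the continuation across the strip, and
we avoid them by constructing an approximate inverse for $\zeta$ from the
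behavior of the M\"obius function in short intervals.

\subsection{Organization of the paper}

Section~\ref{sec:background} collects the results we cite and sets up the
quadrature on primes. Section~\ref{sec:inverse} constructs the approximate
inverse, which is needed only for Theorem~\ref{thm:pnt}. In
Section~\ref{sec:linear} we solve the linear problem and prove
Theorem~\ref{thm:interpolation}, and in Section~\ref{sec:euler} we impose the
Euler product and prove Theorems~\ref{thm:convexity}, \ref{thm:pnt},
and~\ref{thm:pole}. We close with open questions in Section~\ref{sec:open}.

\section{Preliminaries and background on short intervals}\label{sec:background}

Fix an admissible gamma factor $\gamma$ and a number $0<\eta\le1$. Unless we
say otherwise, constants may depend on $\gamma$ and $\eta$, but not on $q$ or
$\omega$. Throughout the paper,
\[
\tau=2+|t|,\qquad\theta=0.59,\qquad\kappa=1-\theta=0.41,\qquad
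\e=\min\Big(\frac1{200},\ \frac12\min_j\Re(\mu_j)\Big).
\]

\subsection{The functional equation}

The function $\chi$ is holomorphic for $\sigma\le1+\e$, and $\chi\chi^*=1$.
Stirling's formula gives
\begin{equation}\label{eq:stirling}
|\gamma(s)|\asymp\tau^{d(\sigma-1)/2+\sum_j\Re(\mu_j)/2}e^{-\pi d|t|/4}
\qquad(-\e\le\sigma\le2),
\end{equation}
and hence
\begin{equation}\label{eq:chi}
|\chi(s)|\asymp\qq(t)^{1/2-\sigma}\qquad(-\e\le\sigma\le1+\e).
\end{equation}

\begin{definition}
A function $D$ on the strip $0\le\sigma\le1$ is \emph{self-dual} if it is
continuous and polynomially bounded, is holomorphic in the interior, and
satisfies $D=\chi D^*$.
\end{definition}

\begin{lemma}\label{lem:glue}
Let $F$ be holomorphic for $\sigma>1$, and continuous and polynomially bounded
for $\sigma\ge1$. If $F$ agrees with a self-dual function $D$ on the line
$\sigma=1$, then $F$ extends to an entire function of finite order satisfying
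\eqref{eq:FE}.
\end{lemma}

\begin{proof}
Set $F=D$ on the strip and $F=\chi F^*$ for $\sigma\le0$. The definitions
agree on the two boundary lines, so $F$ is entire by Morera's theorem. It has
finite order because $\log|\chi(s)|\le O_q(|s|\log(2+|s|)+1)$ for
$\sigma\le0$. The functional equation holds on the strip, and therefore
everywhere.
\end{proof}

\subsection{Arithmetic in short intervals}

We use three classical theorems. In each of them $x\to\infty$ and
$x^{0.585}\le y\le x$; note that $7/12<0.585<\theta$. Huxley \cite{Hu} proved
that
\begin{equation}\label{eq:huxley}
\#\{p:x<p\le x+y\}\sim y/\log x.
\end{equation}
Ramachandra \cite{Ra} (see also Motohashi \cite{Mo}) proved that the M\"obius
function satisfies
\begin{equation}\label{eq:mobius}
\sum_{x<n\le x+y}\mu(n)\ll_Ay(\log x)^{-A}
\end{equation}
for every $A$. Shiu \cite{Sh} proved that, uniformly over multiplicative
functions $g$ with $0\le g\le1$,
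\begin{equation}\label{eq:shiu}
\sum_{x<n\le x+y}g(n)\ll\frac y{\log x}\exp\Big(\sum_{p\le2x}\frac{g(p)}p\Big).
\end{equation}
We also use standard facts about $\zeta$ from \cite[Chapters~3 and~5]{Ti}. The
function $1/\zeta$ and each of its derivatives are continuous and polynomially
bounded on $\sigma\ge1$, and $\zeta(s)\ll\tau^\e$ when $\sigma\ge1-\e$ and
$|s-1|\ge\e$.

\subsection{Measures and quadrature}

Fix a large absolute constant $X\ge8$. Let $x_0=X$, let
$x_{j+1}=x_j+x_j^\theta$ for $j\ge0$, and let $x_j=2^jX$ for $j<0$. The
\emph{cells} $I_j=(x_j,x_{j+1}]$ partition $(0,\infty)$, and
$x_{j+1}\le2x_j$ for all $j$. By \eqref{eq:huxley}, we can choose $X$ so that
each fifth of each cell $I_j$ with $j\ge0$ contains $\asymp|I_j|/\log x_j$
primes.

Our weight function is
\[
w(x)=(1+|\log x|)^{-1-\eta}.
\]
It changes by a bounded factor on each cell, and it satisfies
\begin{equation}\label{eq:w}
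\int_0^\infty w(y)\,\frac{dy}y<\infty\quad\text{and}\quad
\int_0^\infty w(x/y)w(y)\,\frac{dy}y\ll w(x).
\end{equation}
The second bound holds because one of $|\log y|$ and $|\log(x/y)|$ is at least
$|\log x|/2$.

Let $\V$ be the Banach space of complex Radon measures $\nu$ on $(0,\infty)$
for which
\[
\|\nu\|=\sup_{j\in\Z}\frac{|\nu|(I_j)}{|I_j|\,w(x_j)}<\infty.
\]
We identify a function $h$ with the measure $h(x)\,dx$, so that $|h|\le Aw$
implies $\|h\|\ll A$. By \eqref{eq:w}, $\int x^{-1}\,d|\nu|\ll\|\nu\|$. Hence
the Mellin transform
\[
\M\nu(s)=\int_0^\infty x^{-s}\,d\nu(x)
\]
converges absolutely on the line $\sigma=1$.

Let $\Pp$ be the Banach space of sequences $c=(c_p)$, indexed by the primes
$p>X$, for which
\[
\|c\|_\Pp=\sup_p|c_p|(\log p)^\eta<\infty.
\]
We identify $c$ with the measure $\sum_pc_p\delta_p$. Then
$\|c\|\ll\|c\|_\Pp$ by our choice of $X$.

\begin{lemma}\label{lem:quadrature}
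There is a bounded linear map $\Pi\colon\V\to\Pp$ such that $\xi$ and $\Pi\xi$
have the same moments of orders $0$, $1$, and $2$ on each cell $I_j$ with
$j\ge0$. It annihilates the measures supported on $(0,X]$, and it takes real
measures to real sequences.
\end{lemma}

\begin{proof}
Fix $j\ge0$, and choose primes $p_1$, $p_2$, and $p_3$ in the first, third,
and last fifths of $I_j$. The Lagrange polynomials $\ell_1,\ell_2,\ell_3$ for
these nodes are bounded by $25$ on $I_j$, and the measure
\[
\sum_{i=1}^3\Big(\int_{I_j}\ell_i\,d\xi\Big)\delta_{p_i}
\]
has the same three moments as $\xi$ on $I_j$. Define $\Pi\xi$ on $I_j$ to be
the average of this measure over all choices of $(p_1,p_2,p_3)$. Its mass at
any one prime is
\[
\ll|\xi|(I_j)\frac{\log x_j}{|I_j|}\ll\|\xi\|(\log x_j)^{-\eta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:continuation}
Let $e$ be a measure such that, for each $j\ge0$, we have
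$|e|(I_j)\le A|I_j|$ and the moments of $e$ on $I_j$ of orders $0$, $1$, and
$2$ vanish. Then
\[
\sum_{j\ge0}\int_{I_j}x^{-s}\,de(x)
\]
converges to a holomorphic function for $\sigma>-0.23$, and it is
$O\big(A\tau^{(1-\sigma)/\kappa+\e}\big)$ for $-\e\le\sigma\le1$.
\end{lemma}

\begin{proof}
We may subtract from $x^{-s}$ its quadratic Taylor polynomial at $x_j$. Since
$|I_j|/x_j=x_j^{-\kappa}$, the $j$-th term is
\[
\ll A|I_j|\,x_j^{-\sigma}\min\big(1,\tau^3x_j^{-3\kappa}\big)
\]
when $\sigma$ is bounded. Thus the series is dominated by a constant times
\[
A\int_1^\infty x^{-\sigma}\min\big(1,\tau^3x^{-3\kappa}\big)\,dx,
\]
and it converges locally uniformly for $\sigma>1-3\kappa=-0.23$. When
$-\e\le\sigma\le1$, splitting the integral at $x=\tau^{1/\kappa}$ shows that
it is $O\big(\tau^{(1-\sigma)/\kappa}\log\tau\big)$.
\end{proof}

\section{An approximate inverse for the zeta function}\label{sec:inverse}

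The next proposition replaces $1/\zeta$ with a function that has no poles in
the critical strip. One can think of it as a mollifier whose length grows with
$|t|$. The important point is that the exponent in its growth bound does not
depend on the accuracy $\delta$.

\begin{proposition}\label{prop:inverse}
For each $\delta>0$ there are a function $P$, holomorphic for $\sigma>-0.23$,
and a measurable function $\psi$ on $(0,\infty)$, such that
\begin{enumerate}
\item $P(s)\ll_\delta\tau^{(1-\sigma)/\kappa+\e}$ for $-\e\le\sigma\le1$,
\item $P(0)=0$,
\item $|\psi|\le\delta w$, and
\item $\zeta(s)P(s)=1+\M\psi(s)$ for $\sigma=1$ and $s\ne1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z=x_J$, with $J$ large. The implied constants below do not depend on
$Z$. We begin by defining a function $f$ that imitates the M\"obius function
beyond $Z$.

On each cell $I_j$ with $j\ge J$, let $f$ be the polynomial of degree at most
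$2$ that has the same moments of orders $0$, $1$, and $2$ as
$\sum_n\mu(n)\delta_n$. The sum of $\mu(n)$ over any initial segment of $I_j$
is $O(|I_j|(\log x_j)^{-5})$. This follows from \eqref{eq:mobius} if the
segment has length at least $x_j^{0.585}$, and it is trivial otherwise.
Partial summation gives
\[
\sum_{n\in I_j}\mu(n)\Big(\frac{n-x_j}{|I_j|}\Big)^k\ll|I_j|(\log x_j)^{-5}
\qquad(k=0,1,2).
\]
After rescaling $I_j$ to the unit interval, we conclude that $f$ and its total
variation on $I_j$ are $O((\log x_j)^{-5})$.

Let $f=0$ on $(0,Z/2]$, and on $(Z/2,Z]$ let $f$ be the linear function
determined by
\begin{equation}\label{eq:twoconditions}
\int_{Z/2}^Zf(x)\,dx=\sum_{n\le Z}\mu(n)\quad\text{and}\quad
\int_{Z/2}^Zf(x)\,\frac{dx}x=-\int_Z^\infty f(x)\,\frac{dx}x.
\end{equation}
To see that it exists, set $f(Zy)=\alpha+\beta y$ and divide the first
equation by $Z$. We obtain a linear system for $(\alpha,\beta)$ with
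determinant $\frac14-\frac38\log2\ne0$. Its right sides are
$O((\log Z)^{-4})$, the first of them by the prime number theorem. Since
there are $O(y^\kappa)$ cells between $X$ and $y$, we now have
\begin{equation}\label{eq:f}
f(y)\ll(\log y)^{-4},\qquad\operatorname{Var}_{(0,y]}f\ll y^\kappa,\qquad
\int_0^\infty f(x)\,\frac{dx}x=0
\end{equation}
for $y>1$.

Let $m=\sum_n\mu(n)\delta_n-f(x)\,dx$, and define
\[
P(s)=\int_{(0,Z]}x^{-s}\,dm(x)+\sum_{j\ge J}\int_{I_j}x^{-s}\,dm(x).
\]
The first term is entire and is bounded on vertical strips. Thus,
Lemma~\ref{lem:continuation} shows that $P$ is holomorphic for $\sigma>-0.23$
and satisfies (1). Property (2) follows from the first equation in
\eqref{eq:twoconditions}. For $\sigma>1$ we have $P=1/\zeta-\M f$, and hence
\begin{equation}\label{eq:zetaP}
\zeta(s)P(s)=1+\M\psi(s),\qquad\text{where }
\psi(x)=-\sum_{n\ge1}\frac{f(x/n)}n.
\end{equation}

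It remains to bound $\psi$, which vanishes for $x\le Z/2$. Let $x>Z/2$. By
\eqref{eq:f}, the terms with $n\le\sqrt x$ contribute $O((\log x)^{-3})$. On
the interval $u\ge\sqrt x$, the function $u\mapsto f(x/u)/u$ has supremum and
total variation $O(x^{(\kappa-1)/2})$. Comparing the remaining sum with an
integral therefore gives
\[
\sum_{n>\sqrt x}\frac{f(x/n)}n
=\int_0^{\sqrt x}f(y)\,\frac{dy}y+O\big(x^{(\kappa-1)/2}\big).
\]
By \eqref{eq:f}, this integral equals $-\int_{\sqrt x}^\infty f(y)\,dy/y$,
which is $O((\log x)^{-3})$. Thus $\psi(x)\ll(\log x)^{-3}\ll w(x)/\log Z$,
and (3) holds when $Z$ is large enough. Finally, (3) and dominated convergence
extend \eqref{eq:zetaP} to the line $\sigma=1$, which proves (4).
\end{proof}

\section{Solutions of the functional equation and the interpolation formula}
\label{sec:linear}

In this section and the next we treat two cases together:
\begin{equation}\label{eq:cases}
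B(s)=1\text{ and }d\ge7,\qquad\text{or}\qquad B(s)=1/\zeta(s)\text{ and }d\ge12.
\end{equation}
We say that we are in the \emph{real case} if $B=1$, $\omega=1$, and all the
$\mu_j$ are real.

\subsection{Correcting a measure at the primes}

\begin{theorem}\label{thm:linear}
Assume \eqref{eq:cases}. There is a constant $C_1$ such that, for each
$\delta_1>0$ and all sufficiently large $q$ (depending on $\delta_1$), there
is a real-linear map $R\colon\V\to\Pp$ with the following properties:
\begin{enumerate}
\item $\|R\nu\|_\Pp\le C_1\|\nu\|$ for all $\nu\in\V$.
\item The unit point mass $\boldsymbol\delta$ at $x=1$ satisfies
$\|R\boldsymbol\delta\|_\Pp\le\delta_1$.
\item For each $\nu\in\V$, the function $B\cdot\M(\nu-R\nu)$ on the line
$\sigma=1$ extends to a self-dual function $D$.
\item If $B=1$, then $D(1/2+it)\ll\|\nu\|\tau^{5/4}$, uniformly in $q$.
\end{enumerate}
In the real case, $R$ takes real measures to real sequences.
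\end{theorem}

\begin{proof}
If $B=1$, set $P=1$, $\psi=0$, and $k=1$. If $B=1/\zeta$, take $P$ and $\psi$
from Proposition~\ref{prop:inverse}, with $\delta$ to be chosen below, and set
$k=2$. In both cases $P/B=1+\M\psi$ on the line $\sigma=1$, except possibly at
$s=1$.

Given $\xi\in\V$, let $e=\xi-\Pi\xi$, so that $\|e\|\ll\|\xi\|$. Define
\[
E(s)=\int_{(0,X]}x^{-s}\,de(x)+\sum_{j\ge0}\int_{I_j}x^{-s}\,de(x).
\]
The first term is holomorphic for $\sigma<1$ and continuous for $\sigma\le1$,
and it is $O(\|\xi\|)$ for $-\e\le\sigma\le1$. By
Lemmas~\ref{lem:quadrature} and~\ref{lem:continuation}, $E$ is holomorphic for
$-0.23<\sigma<1$, is continuous up to the line $\sigma=1$, and equals $\M e$
on that line. Moreover,
\begin{equation}\label{eq:E}
E(s)\ll\|\xi\|\tau^{(1-\sigma)/\kappa+\e}\qquad(-\e\le\sigma\le1).
\end{equation}
Since $\chi\chi^*=1$, the function
\begin{equation}\label{eq:D}
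D=EP+\chi\cdot(EP)^*
\end{equation}
is self-dual. We will show that $D/B$ is the Mellin transform of $e$ plus a
small density.

Consider $K=\chi\cdot(EP)^*/B$ on the strip $1-\e\le\sigma\le1+\e$. It is
holomorphic there, because when $B=1/\zeta$ the pole of $\zeta$ is canceled by
$P^*(1)=\overline{P(0)}=0$. By \eqref{eq:chi}, \eqref{eq:E}, and
Proposition~\ref{prop:inverse},
\[
K(s)\ll_\delta\|\xi\|\,q^{1/2-\sigma}\,
\tau^{d(1/2-\sigma)+k(\sigma/\kappa+\e)+\e}
\]
on this strip when $|s-1|\ge\e$. The exponent of $\tau$ decreases with both
$\sigma$ and $d$. Since $1/\kappa<2.44$ and $\e\le1/200$, it is at most
\[
-7(0.495)+2.44+0.01<-1.01\qquad\text{or}\qquad-12(0.495)+4.88+0.015<-1.01
\]
in the two cases of \eqref{eq:cases}. Therefore
\[
u(x)=\frac1{2\pi i}\int_{(\sigma)}K(s)x^{s-1}\,ds
\]
converges absolutely and is independent of $\sigma\in[1-\e,1+\e]$. Taking
$\sigma=1\pm\e$ gives
\[
u(x)\ll_\delta\|\xi\|\,q^{-1/2+\e}\min(x^\e,x^{-\e})
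\ll\|\xi\|\,q^{-1/2+\e}w(x),
\]
and $\M u=K$ on the line $\sigma=1$ by Mellin inversion.

Next, let
\[
v(x)=\int_0^\infty\psi(x/y)\,\frac{de(y)}y.
\]
Because $w$ changes by a bounded factor on each cell, \eqref{eq:w} yields
\[
|v(x)|\ll\delta\|e\|\int_0^\infty w(x/y)w(y)\,\frac{dy}y\ll\delta\|\xi\|w(x),
\]
with constants independent of $\delta$. By Fubini's theorem,
$\M v=E\cdot\M\psi$ on the line $\sigma=1$.

Define $T\xi=u+v$. Then $T\colon\V\to\V$ is real-linear, and
\[
\|T\|\le O(\delta)+O_\delta\big(q^{-1/2+\e}\big).
\]
We can make $\|T\|$ as small as we wish by choosing first $\delta$ and then
$q$. On the line $\sigma=1$,
\begin{equation}\label{eq:key}
B\cdot\M(\xi-\Pi\xi+T\xi)=B\cdot\big(E(1+\M\psi)+K\big)=D,
\end{equation}
first for $s\ne1$ and then for $s=1$ by continuity.

Assume that $\|T\|\le1/2$. Given $\nu\in\V$, let $\xi=(1+T)^{-1}\nu$, so that
$\|\xi\|\le2\|\nu\|$, and set $R\nu=\Pi\xi$. Then (1) holds with
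$C_1=2\|\Pi\|$. Since $\nu-R\nu=\xi-\Pi\xi+T\xi$, property (3) is
\eqref{eq:key}. If $\nu=\boldsymbol\delta$, then $\Pi\nu=0$, and hence
$R\nu=-\Pi T\xi$. This proves (2) once $\|T\|$ is small enough. Property (4)
follows from \eqref{eq:E} and \eqref{eq:D}, because $|\chi|=1$ on the critical
line and $1/(2\kappa)+\e<5/4$. Finally, in the real case
$K(\overline s)=\overline{K(s)}$ whenever $\xi$ is real, so $T$ and $R$
preserve real measures.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:interpolation}}

Take $B=1$ and fix $x>0$. Because $R$ is real-linear, there are $A,A'\in\Pp$
such that $R(z\delta_x)=zA+\overline zA'$ for all $z\in\C$. On the line
$\sigma=1$, let
\[
D_1(s)=x^{-s}-\sum_pA_pp^{-s}\quad\text{and}\quad D_2(s)=-\sum_pA'_pp^{-s}.
\]
Then $zD_1+\overline zD_2$ extends to a self-dual function for every $z$.
Taking $z=1$ and $z=i$ shows that $D_1$ and $D_2$ both extend to the strip,
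and that $D_1=\chi D_2^*$. The function $\varphi$ is entire and decreases
rapidly in vertical strips, so we may shift the contour to obtain
\begin{align*}
f(x)-\sum_pA_pf(p)&=\frac1{2\pi i}\int_{(1)}\varphi(s)D_1(s)\,ds\\
&=\frac1{2\pi i}\int_{(0)}\varphi(s)\chi(s)D_2^*(s)\,ds
=-\sum_p\overline{A'_p}\,\widehat f(p).
\end{align*}
The sums and integrals can be interchanged because $\sum_p|A_p|/p$ and
$\sum_p|A'_p|/p$ converge. Thus the theorem holds with $a_p(x)=A_p$ and
$\widetilde a_p(x)=-\overline{A'_p}$ for $p>X$, and with both equal to zero for
$p\le X$.\qed

\section{Euler products and the proofs of the main theorems}\label{sec:euler}

\subsection{Imposing the Euler product}

Given $c\in\Pp$, set $c_p=0$ for $p\le X$, and extend $c$ to a completely
multiplicative sequence $(c_n)_{n\ge1}$. Let
\[
N(c)=\sum_{n\text{ composite}}c_n\delta_n.
\]

\begin{lemma}\label{lem:nonlinear}
There is a constant $C_2$ such that if $\|c\|_\Pp,\|c'\|_\Pp\le r\le1/2$, then
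\[
\|N(c)-N(c')\|\le C_2r\|c-c'\|_\Pp.
\]
\end{lemma}

\begin{proof}
Let $g$ be the completely multiplicative function with $g(p)=(\log p)^{-\eta}$
for $p>X$ and $g(p)=0$ otherwise. If $n$ is a product of $k\ge2$ primes, then
telescoping gives
\[
|c_n-c'_n|\le kr^{k-1}\|c-c'\|_\Pp\,g(n)\le2r\|c-c'\|_\Pp\,g(n).
\]
It therefore suffices to prove that
\begin{equation}\label{eq:majorant}
\sum_{n\in I_j}g(n)\ll|I_j|(\log x_j)^{-1-\eta}
\end{equation}
for $j\ge0$. Write $x=x_j$ and $y=x^{\eta/5}$. We may assume that $x$ is
large, since $g\le1$.

First consider the $n$ that have a prime factor greater than $y$. For them
$g(n)\le(\log y)^{-\eta}g_1(n)$, where $g_1$ is completely multiplicative,
$g_1(p)=g(p)$ for $p\le y$, and $g_1(p)=1$ for $p>y$. The sum
$\sum_{p\le2x}g_1(p)/p$ is bounded, because $\sum_p1/(p(\log p)^\eta)$
converges and $\sum_{y<p\le2x}1/p\ll1$. By \eqref{eq:shiu}, these $n$
contribute $O(|I_j|(\log x)^{-1-\eta})$.

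Now suppose that all the prime factors of $n$ lie in $(X,y]$. By collecting
them greedily, we can write $n=n_1\cdots n_kn'$ with $y<n_i\le y^2$ and
$n'\le y$. Then $y^{2k+1}>x$, and so $k\ge2/\eta$. A product of numbers that
are all at least $2$ is at least their sum, and $\log p\ge2$ for $p>X$. Hence
$g(n_i)\le(\log n_i)^{-\eta}\le(\log y)^{-\eta}$, and
$g(n)\le(\log y)^{-2}$. These $n$ contribute $O(|I_j|(\log x)^{-2})$, which
completes the proof of \eqref{eq:majorant}.
\end{proof}

The following proposition says that every sufficiently small measure can be
matched by an Euler product, up to a self-dual error.

\begin{proposition}\label{prop:euler}
Assume \eqref{eq:cases}. There are constants $r_0,q_0>0$ such that the
following holds for $q\ge q_0$. For each $h\in\V$ with $\|h\|\le r_0$, there
exists $c\in\Pp$ with $\|c\|_\Pp\le1/2$ such that
\[
G(s)=\sum_{n\ge1}c_nn^{-s}=\prod_{p>X}\big(1-c_pp^{-s}\big)^{-1}
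\]
converges absolutely for $\sigma\ge1$, and $B\cdot(G-\M h)$ extends from the
line $\sigma=1$ to a self-dual function $D$. If $B=1$, then
$D(1/2+it)\ll\tau^{5/4}$, uniformly in $q$ and $h$. In the real case, $c$ is
real if $h$ is.
\end{proposition}

\begin{proof}
Choose $0<r\le1/2$ with $C_1C_2r\le1/3$, and let $r_0=r/(3C_1)$. Apply
Theorem~\ref{thm:linear} with $\delta_1=r/3$, and define
\[
\Psi(c)=-R\big(\boldsymbol\delta+N(c)-h\big)
\]
on the closed ball of radius $r$ in $\Pp$. By Lemma~\ref{lem:nonlinear},
$\Psi$ has Lipschitz constant at most $1/3$. Since $N(0)=0$, we have
$\|\Psi(0)\|_\Pp\le2r/3$. Thus $\Psi$ is a contraction of the ball, and it has
a fixed point $c$. This fixed point is the limit of the iterates of $0$, so it
is real in the real case if $h$ is real.

Let $\nu=\boldsymbol\delta+N(c)-h$. Then $\|\nu\|\ll1$, and
\[
\sum_{n\ge1}c_n\delta_n-h=\boldsymbol\delta+c+N(c)-h=\nu-R\nu.
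\]
In particular $\sum_nc_n\delta_n\in\V$, which gives $\sum_n|c_n|/n<\infty$.
The remaining assertions are parts (3) and (4) of Theorem~\ref{thm:linear}.
\end{proof}

Note that $G$ is bounded, continuous, and nonzero on $\sigma\ge1$, and that
$|c_p|\le1/2$. It follows that each of $G$, $G/\zeta$, and $G\zeta$ satisfies
axioms (1) and (4) of the Selberg class. Indeed, its $n$-th coefficient is
bounded by the number of divisors of $n$, and the coefficients of its
logarithm are bounded.

\subsection{Proof of Theorem~\ref{thm:convexity}}

We take $B=1$ and choose $h$ to be a sum of wave packets. Let $t_0=0$ and
$t_k=2^k$ for $k\ge1$, and set
\[
Y_k=\qq(t_k)^{1/2}\quad\text{and}\quad
A_k=Y_k^{1/2}w(Y_k)\asymp\frac{\qq(t_k)^{1/4}}{(\log\qq(t_k))^{1+\eta}}.
\]
Write $\gamma_q(s)=q^{s/2}\gamma(s)$, fix a square root of $\omega$, and define
the entire functions
\[
H_k(s)=\omega^{1/2}A_k\,\frac{|\gamma_q(1/2+it_k)|}{\gamma_q(s)}\,
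e^{(s-1/2-it_k)^2}.
\]
The Gaussian factor is invariant under $f\mapsto f^*$, and hence
$H_k=\chi H_k^*$. By \eqref{eq:stirling},
\[
\Big|\frac{\gamma_q(1/2+it_k)}{\gamma_q(s)}\Big|
\ll Y_k^{1/2-\sigma}e^{O(|t-t_k|)}
\]
for $0\le\sigma\le2$, and so
\begin{equation}\label{eq:Hk}
H_k(s)\ll w(Y_k)\,Y_k^{1-\sigma}e^{-(t-t_k)^2/2}
\end{equation}
in that range. It follows that $H=\sum_{k\ge0}H_k$ is self-dual. On the
critical line, every function $\omega^{-1/2}\gamma_qH_k$ is positive. The
terms of the sum therefore do not cancel, and
\begin{equation}\label{eq:Hlarge}
|H(1/2+it_k)|\ge|H_k(1/2+it_k)|=A_k.
\end{equation}

Let $h_k(x)=\frac1{2\pi i}\int_{(1)}H_k(s)x^{s-1}\,ds$. Moving the contour to
$\sigma=0$ or $\sigma=2$ and using \eqref{eq:Hk}, we find that
\[
h_k(x)\ll w(Y_k)\min\Big(\frac x{Y_k},\frac{Y_k}x\Big)
\ll w(x)\min\Big(\frac x{Y_k},\frac{Y_k}x\Big)^{1/2},
\]
where the second step uses $w(Y_k)\le w(x)(1+|\log(x/Y_k)|)^2$. Since
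$Y_{k+1}\ge2Y_k$, we have $\sum_k|h_k|\ll w$, uniformly in $q$. Hence there is
a constant $\rho>0$, independent of $q$, for which $h=\rho\sum_kh_k$ satisfies
$\|h\|\le r_0$. By Mellin inversion and dominated convergence, $\M h=\rho H$ on
the line $\sigma=1$.

Let $F$ be the function $G$ supplied by Proposition~\ref{prop:euler}. On the
line $\sigma=1$ it equals the self-dual function $\rho H+D$. By
Lemma~\ref{lem:glue}, it is an entire member of $\Sel$ satisfying
\eqref{eq:FE}, and $F=\rho H+D$ throughout the critical strip. By
\eqref{eq:Hlarge},
\[
|F(1/2+it_k)|\ge\rho A_k-O\big((2+t_k)^{5/4}\big).
\]
Finally, $A_k\gg\qq(t_k)^{1/5}\ge q^{1/5}(2+t_k)^{7/5}$. When $q$ is large
enough, the right side is therefore at least $\rho A_k/2$ for every
$k\ge0$.\qed

\subsection{Proof of Theorem~\ref{thm:pnt}}

Apply Proposition~\ref{prop:euler} with $B=1/\zeta$, $\eta=1$, and $h=0$, and
let $F=G/\zeta$. This function is continuous and polynomially bounded for
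$\sigma\ge1$, and it agrees with a self-dual function on the line $\sigma=1$.
By Lemma~\ref{lem:glue}, it is an entire member of $\Sel$ satisfying
\eqref{eq:FE}. As $s\to1^+$ we have $F(s)/(s-1)\to G(1)\ne0$, so $F$ has a
simple zero at $s=1$. Its coefficient at $p$ is $c_p-1=-1+O(1/\log p)$.\qed

\subsection{Proof of Theorem~\ref{thm:pole}}

Let $\gamma(s)=\Gamma_\R(s+1)^{d-1}$, which is admissible of degree
$d-1\ge7$. Take $B=1$, $\omega=1$, and $\eta=1$, and fix $q\ge q_0$. We are
then in the real case. Let $\chi_0(s)=\Gamma_\R(1-s)/\Gamma_\R(s)$, so that
$\zeta=\chi_0\zeta^*$. For $\rho>0$, the entire function
\[
H(s)=\frac{\rho\,e^{(s-1/2)^2}}{q^{s/2}\Gamma_\R(s)\gamma(s)}
\]
satisfies $H=\chi_0\chi H^*$, and it has no zeros for $\sigma>0$. The
restriction of $H/\zeta$ to the line $\sigma=1$ is a Schwartz function of $t$.
It therefore equals $\M h$ for a real function $h$ with
$h(x)\ll_q\rho(1+|\log x|)^{-2}$. Choose $\rho$ so small that $\|h\|\le r_0$,
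let $G$ and $D$ be as in Proposition~\ref{prop:euler}, and set $F=\zeta G$.

On the line $\sigma=1$ we have
\[
(s-1)F=(s-1)(H+\zeta D).
\]
The left side is continuous for $\sigma\ge1$, and the right side is continuous
for $0\le\sigma\le1$. By Morera's theorem, $(s-1)F$ continues holomorphically
to $\sigma>0$, and $F=H+\zeta D$ in the critical strip. There it satisfies
$F=\chi_0\chi F^*$. As in Lemma~\ref{lem:glue}, this equation continues $F$ to
$\sigma\le0$ with finite order. No pole arises at $s=0$, because
$\chi_0(0)=0$. Thus $F\in\Sel$, with gamma factor $\Gamma_\R(s)\gamma(s)$ of
degree $d$.

Since $G(1)\ne0$, the function $F$ has a simple pole at $s=1$. Its
coefficients are multiplicative, and the coefficient at $p^k$ is
$1+c_p+\dots+c_p^k$, which is positive because $-1/2\le c_p\le1/2$. If
$\varrho$ is a nontrivial zero of $\zeta$, then
$F(\varrho)=H(\varrho)\ne0$.\qed

\section{Generalizations and open questions}\label{sec:open}

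We have not tried to minimize the degrees in our theorems. They are determined
by the exponent $7/12$ in \eqref{eq:huxley} and \eqref{eq:mobius}, and by our
use of pointwise bounds in \eqref{eq:E}. Some lower bound on the degree is
necessary. The functions in $\Sel$ of degree strictly between $0$ and $2$ are
$\zeta$ and the shifts of primitive Dirichlet $L$-functions
\cite{KP99,KP11}, and none of the phenomena above occurs for them.

\begin{problem}
What is the least degree in which the exponent in the convexity bound is
attained in $\Sel$? What is the least degree in which a member of $\Sel$
vanishes on the line $\sigma=1$?
\end{problem}

Theorem~\ref{thm:convexity} and \eqref{eq:sound} determine the extremal power
of the logarithm, but they leave a gap of size $(\log\qq)^{o(1)}$. Our argument
needs $\eta>0$ for the convergence in \eqref{eq:w}.

\begin{problem}
Among the functions to which \eqref{eq:sound} applies, with $\gamma$ fixed,
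how large can $|F(1/2)|\,q^{-1/4}\log q$ be as $q\to\infty$?
\end{problem}

The classical proofs of nonvanishing on $\sigma=1$ use a Rankin--Selberg
convolution, and Theorem~\ref{thm:pnt} shows that some such input is needed.
Soundararajan and Thorner \cite{ST} obtained a logarithmic saving over
convexity from axioms that include these convolutions. Our construction gives
no control over them.

\begin{problem}
Do the axioms of \cite{ST} imply a power saving over the convexity bound?
\end{problem}

\begin{thebibliography}{CKMRV}

\bibitem[AIM]{AIM} American Institute of Mathematics, \emph{The Riemann
Hypothesis}, problem list, section on the Selberg class,
\url{https://aimath.org/WWN/rh/}.

\bibitem[BR]{BR} I.~Bochkov and R.~Romanov, \emph{On zeroes and poles of
Helson zeta functions}, arXiv:2106.15949.

\bibitem[BRS]{BRS} A.~Bondarenko, D.~Radchenko, and K.~Seip, \emph{Fourier
interpolation with zeros of zeta and $L$-functions}, Constr. Approx.
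\textbf{57} (2023), 405--461.

\bibitem[CKMRV]{CKMRV} H.~Cohn, A.~Kumar, S.~D. Miller, D.~Radchenko, and
M.~Viazovska, \emph{Universal optimality of the $E_8$ and Leech lattices and
interpolation formulas}, Ann. of Math. (2) \textbf{196} (2022), 983--1082.

\bibitem[CG93]{CG93} J.~B. Conrey and A.~Ghosh, \emph{On the Selberg class of
Dirichlet series: small degrees}, Duke Math. J. \textbf{72} (1993), 673--693.

\bibitem[CG06]{CG06} J.~B. Conrey and A.~Ghosh, \emph{Remarks on the
generalized Lindel\"of hypothesis}, Funct. Approx. Comment. Math. \textbf{36}
(2006), 71--78.

\bibitem[DMV]{DMV} H.~G. Diamond, H.~L. Montgomery, and U.~M.~A. Vorhauer,
\emph{Beurling primes with large oscillation}, Math. Ann. \textbf{334} (2006),
1--36.

\bibitem[FPRS]{FPRS} D.~W. Farmer, A.~Pitale, N.~C. Ryan, and R.~Schmidt,
\emph{Analytic $L$-functions: definitions, theorems, and connections}, Bull.
Amer. Math. Soc. \textbf{56} (2019), 261--280.

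\bibitem[HB]{HB} D.~R. Heath-Brown, \emph{Convexity bounds for
$L$-functions}, Acta Arith. \textbf{136} (2009), 391--395.

\bibitem[Hu]{Hu} M.~N. Huxley, \emph{On the difference between consecutive
primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem[JS]{JS} H.~Jacquet and J.~A. Shalika, \emph{A non-vanishing theorem
for zeta functions of $\mathrm{GL}_n$}, Invent. Math. \textbf{38} (1976),
1--16.

\bibitem[KP99]{KP99} J.~Kaczorowski and A.~Perelli, \emph{On the structure of
the Selberg class, I: $0\le d\le1$}, Acta Math. \textbf{182} (1999), 207--241.

\bibitem[KP03]{KP03} J.~Kaczorowski and A.~Perelli, \emph{On the prime number
theorem for the Selberg class}, Arch. Math. (Basel) \textbf{80} (2003),
255--263.

\bibitem[KP11]{KP11} J.~Kaczorowski and A.~Perelli, \emph{On the structure of
the Selberg class, VII: $1<d<2$}, Ann. of Math. (2) \textbf{173} (2011),
1397--1441.

\bibitem[KNS]{KNS} A.~Kulikov, F.~Nazarov, and M.~Sodin, \emph{Fourier
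uniqueness and non-uniqueness pairs}, arXiv:2306.14013.

\bibitem[Mo]{Mo} Y.~Motohashi, \emph{On the sum of the M\"obius function in a
short segment}, Proc. Japan Acad. \textbf{52} (1976), 477--479.

\bibitem[Ne]{Ne} P.~D. Nelson, \emph{Bounds for standard $L$-functions},
arXiv:2109.15230.

\bibitem[Pe]{Pe} A.~Perelli, \emph{Converse theorems: from the Riemann zeta
function to the Selberg class}, arXiv:1605.02354.

\bibitem[RV]{RV} D.~Radchenko and M.~Viazovska, \emph{Fourier interpolation on
the real line}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019),
51--81.

\bibitem[Ra]{Ra} K.~Ramachandra, \emph{Some problems of analytic number
theory}, Acta Arith. \textbf{31} (1976), 313--324.

\bibitem[RS]{RS} J.~P.~G. Ramos and M.~Sousa, \emph{Fourier uniqueness pairs
of powers of integers}, J. Eur. Math. Soc. \textbf{24} (2022), 4327--4351.

\bibitem[Se]{Se} K.~Seip, \emph{Universality and distribution of zeros and
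poles of some zeta functions}, J. Anal. Math. \textbf{141} (2020), 331--381.

\bibitem[Sel]{Sel} A.~Selberg, \emph{Old and new conjectures and results about
a class of Dirichlet series}, Proceedings of the Amalfi Conference on Analytic
Number Theory (Maiori, 1989), Univ. Salerno, 1992, pp.~367--385.

\bibitem[Sh]{Sh} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative
functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem[So]{So} K.~Soundararajan, \emph{Weak subconvexity for central values
of $L$-functions}, Ann. of Math. (2) \textbf{172} (2010), 1469--1498.

\bibitem[ST]{ST} K.~Soundararajan and J.~Thorner, \emph{Weak subconvexity
without a Ramanujan hypothesis}, Duke Math. J. \textbf{168} (2019),
1231--1268.

\bibitem[Ti]{Ti} E.~C. Titchmarsh, \emph{The theory of the Riemann
zeta-function}, second ed., revised by D.~R. Heath-Brown, Oxford University
Press, 1986.

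\end{thebibliography}

\end{document}
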